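\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[parfill]{parskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\tail}{\overline{\Phi}}
\newcommand{\sdp}{\operatorname{sdp}}

\title{Approximating Vertex Cover within $2-\Omega\big(\sqrt{\log\log n/\log n}\big)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized polynomial-time algorithm that approximates weighted \textsc{vertex cover} on all $n$-vertex graphs within a factor $2-c\sqrt{\ln\ln n/\ln n}$, for every constant $c<1/\sqrt2$. To our knowledge, this is the first asymptotic improvement on the factor $2-\Theta(1/\sqrt{\log n})$ of Karakostas (ICALP 2005). It matches a lower bound of Hatami, Magen, and Markakis, so the semidefinite relaxation with triangle inequalities has integrality gap $2-\Theta(\sqrt{\log\log n/\log n})$.

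The same rounding finds an independent set of size $n^{1-O(\e^2)}$ in every graph that has one of size $(\frac12-\e)n$. The previously stated guarantee for this problem was $n^{1-O(\e)}$, and better bounds relied on assumptions such as expansion. The quadratic exponent is also optimal for the relaxation.

Both results follow from one analysis of Gaussian threshold rounding. It is a self-contained chaining argument in the spirit of Arora, Rao, and Vazirani that works at every threshold and tracks a single weighted average.
\end{abstract}

\section{Introduction}

The endpoints of a maximal matching form a vertex cover of at most twice the minimum size. No fixed factor below $2$ is achievable in polynomial time under the Unique Games Conjecture \cite{KR08}, and a recent preprint obtains this conclusion from $\mathrm P\ne\mathrm{NP}$ alone \cite{Ope26}. What remains is to determine how fast the best ratio approaches $2$ as the number $n$ of vertices grows.

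Bar-Yehuda and Even \cite{BE85} and Monien and Speckenmeyer \cite{MS85} obtained the ratio $2-\Theta(\log\log n/\log n)$. Halperin \cite{Hal02} improved the constant by semidefinite programming. Karakostas \cite{Kar09} then reached $2-\Theta(1/\sqrt{\log n})$ by adding triangle inequalities and applying the structure theorem of Arora, Rao, and Vazirani \cite{ARV09}. Hatami, Magen, and Markakis \cite{HMM08} showed that this approach cannot beat $2-O(\sqrt{\log\log n/\log n})$, which left a factor $\sqrt{\log\log n}$ between the two bounds.

\paragraph{With and without expansion.}
The difficult instances are graphs whose largest independent set has size $(\frac12-\e)n$. In sufficiently strong one-sided expanders, Bafna, Hsieh, and Kothari \cite{BHK25} find an independent set of linear size. Buhai, Hua, Steurer, and V\'ari-Kakas \cite{BHSV25} find one of size $(\frac12-O(\e))n$ and deduce a $1.6667$-approximation for \textsc{vertex cover} on these graphs.

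The worst-case benchmark for this line of work is an independent set of size $n^{1-O(\e)}$ \cite[Appendix~B]{BHK25}, found by the rounding of Karger, Motwani, and Sudan \cite{KMS98}. We improve both worst-case guarantees, with no assumption on the graph.

\subsection*{Results}

\paragraph{Vertex covers in general graphs.}

\begin{theorem}[Vertex cover, see Theorem~\ref{thm:vc} for full version]
For every constant $c<1/\sqrt2$, a randomized polynomial-time algorithm approximates weighted \textsc{vertex cover} on $n$-vertex graphs, for all large enough $n$, within the factor
\[
2-c\sqrt{\frac{\ln\ln n}{\ln n}}\,.
\]
\end{theorem}

\paragraph{Independent sets and colorings.}

\begin{theorem}[Large independent sets, see Theorem~\ref{thm:is} for full version]
For every fixed $0<\e\le\frac1{10}$, a randomized polynomial-time algorithm takes an $n$-vertex graph with an independent set of size $(\frac12-\e)n$ and outputs an independent set of size $n^{1-16\e^2-O(\e^4)-o(1)}$.
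\end{theorem}

For comparison, the recent rounding of Deguchi, Kawarabayashi, Yoneda, and Yoneda \cite{DKYY26} finds an independent set of size $n^{1-\frac{k-2}{k+2}-o(1)}$ from a vector $k$-coloring. Its loss in the exponent is linear in $k-2$. By the examples of Feige, Langberg, and Schechtman \cite{FLS04}, a loss that is linear up to a logarithmic factor is unavoidable for vector colorings.

\begin{corollary}[Coloring, see Corollary~\ref{cor:col} for full version]
For small fixed $\e>0$, graphs of fractional chromatic number at most $2+\e$ can be colored with $n^{\e^2+O(\e^4)+o(1)}$ colors in randomized polynomial time.
\end{corollary}

\paragraph{Tightness for the relaxation.}
Our algorithms round the relaxation used by Karakostas. Together with known examples, they determine its quality.

\begin{theorem}[Integrality gap, see Theorems~\ref{thm:vc} and~\ref{thm:gap}]
The semidefinite relaxation of \textsc{vertex cover} with triangle inequalities has integrality gap $2-\Theta(\sqrt{\log\log n/\log n})$.
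\end{theorem}

Only the upper bound on the gap is new. The lower bound is due to \cite{HMM08}, building on Charikar \cite{Cha02}. We include a short proof because the same examples show that the exponent $\Theta(\e^2)$ is optimal for the relaxation.

\paragraph{Related work and limitations.}
The rounding step, a Gaussian threshold followed by the removal of conflicts, comes from \cite{KMS98}. Halperin \cite{Hal02} already gained a $\log\log n$ factor by letting the threshold grow. Extracting matchings from a failed rounding and chaining them into long paths is the method of \cite{ARV09}, later simplified by Lee \cite{Lee05} and Sherman \cite{She09}.

Chang, Naor, and Ren \cite{CNR24} prove versions of the structure theorem of \cite{ARV09} that trade the measure of the separated sets against their distance. We expect that Theorem~\ref{thm:round}, with unspecified constants, could also be derived along those lines. We are not aware of its consequences for vertex covers or independent sets having been drawn. Our proof does not use any of these structure theorems.

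The main open question behind \cite{BHK25,BHSV25} is whether $3$-colorable graphs can be colored efficiently with $n^{\delta}$ colors for every $\delta>0$. We do not resolve it, and our bounds do not improve the exponent for $3$-coloring.

\section{Techniques}

The relaxation assigns a unit vector $v_i$ to every vertex. If it claims an independent set of relative size $\frac12-\e$, then, in the main case, adjacent vertices receive nearly opposite vectors: $\ip{v_i,v_j}\le-1+2\gamma$ with $\gamma\approx2\e$. By the triangle inequalities, this error grows at most linearly along walks. The endpoints of a walk therefore stay correlated, up to sign, for about $1/(2\gamma)$ steps.

\paragraph{Small independent sets suffice.}
After standard preprocessing, every vertex cover has at least half of the total weight. If the relaxation certifies that every cover has weight $\frac12+\e$, then taking all vertices gives a ratio of about $2-4\e$. Otherwise, an independent set of weight only $2\e$ gives the same ratio.

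The structure theorem of \cite{ARV09} yields an independent set of \emph{constant} weight for $\e=O(1/\sqrt{\log n})$, which is much more than is needed. We prove that weight roughly $\exp(-16\e^2\ln n)$ is attainable for larger $\e$ as well. This quantity stays above $2\e$ until $\e$ is of order $\sqrt{\log\log n/\log n}$.

\paragraph{Failure of the rounding gives matchings.}
Sample a Gaussian vector $g$, keep the vertices with $\ip{g,v_i}\ge t$, and remove a maximal fractional matching among them. If little weight survives, then for typical $g$ most of the selected weight is matched. For every matched edge $ij$, the nearby vectors $v_i$ and $-v_j$ have projections on $g$ that differ by at least $2t$.

\paragraph{Chaining by averaging.}
Let $h_k(i,g)$ be the largest projection on $g$ of a signed vector within $k$ steps of $i$, after removing its component along $v_i$. Prepending a matched edge $ij$ to the best walk from $j$ shows that
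\[
h_{k+1}(i,-g)\ \ge\ h_k(j,g)+\Omega(t)
\]
as long as $k$ is at most about $1/(2\gamma)$. We sum this inequality over the matching. Since the matching is symmetric, each vertex appears with the same weight on both sides.

It remains to take expectations, although the matching depends on $g$. Removing the component along $v_i$ makes $h_k(i,g)$ independent of the rare event that $i$ is selected. Given selection, being matched has constant probability on average, so it biases $h_k$ by only $O(1)$.

Hence one weighted average of the expectations $\E h_k(i,g)$ grows by $\Omega(t)$ per step and reaches about $t/(2\gamma)$. A maximum of $2n$ standard Gaussians has expectation at most $\sqrt{2\ln 2n}$. So the rounding can fail only for $t\le(2+o(1))\gamma\sqrt{2\ln 2n}+O(1)$, where $o(1)$ tends to $0$ with $\gamma$.

\section{Definitions and notation}

Graphs $G=(V,E)$ carry nonnegative vertex weights $w_i$, and $w(S)=\sum_{i\in S}w_i$. We write $y^+=\max(y,0)$. For unit vectors $a,b$, let $d(a,b)=(1-\ip{a,b})/2$.

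\begin{definition}[The relaxation]
A \emph{vector solution} for $G$ consists of unit vectors $v_0$ and $(v_i)_{i\in V}$ such that
\begin{align}
\ip{v_0+v_i,\,v_0+v_j}&=0 &&\text{for all } ij\in E,\label{eq:edge}\\
d(a,c)&\le d(a,b)+d(b,c) &&\text{for all } a,b,c\in\{\pm v_0\}\cup\{\pm v_i: i\in V\}.\label{eq:tri}
\end{align}
The \emph{excess} of vertex $i$ is $y_i=-\ip{v_0,v_i}/2\in[-\frac12,\frac12]$. We let $\sdp(G)$ be the minimum of $\sum_i w_i(\frac12+y_i)$ over all vector solutions.
\end{definition}

A vertex cover gives a vector solution with $v_i=-v_0$ on the cover and $v_i=v_0$ elsewhere. Thus $\sdp(G)$ is at most the weight of every vertex cover. Expanding \eqref{eq:edge} gives
\begin{equation}\label{eq:excess}
y_i+y_j=d(v_i,-v_j)\ge0\qquad\text{for all } ij\in E.
\end{equation}
In particular, the vertices of negative excess form an independent set, and $(\frac12+y_i)_{i\in V}$ is a fractional vertex cover.

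\begin{definition}[Alternating embedding]
Unit vectors $(v_i)_{i\in V}$ form a \emph{$\gamma$-alternating embedding} of $G$ if every walk $i_0,i_1,\dots,i_\ell$ satisfies
\[
(-1)^\ell\ip{v_{i_0},v_{i_\ell}}\ge1-2\ell\gamma .
\]
\end{definition}

Let $g$ denote a standard Gaussian vector, and let $\tail(t)$ be the probability that a standard Gaussian variable is at least $t$.

\begin{fact}[Standard Gaussian estimates]\label{fact:gauss}
Every $1$-Lipschitz function of $g$ has variance at most $1$. For vectors $z_1,\dots,z_M$ of norm at most $1$, we have $\E\max_s\ip{g,z_s}\le\sqrt{2\ln M}$. For $t\ge3$, we have $\tail(t)\ge e^{-t^2/2}/(3t)$.
\end{fact}

As usual, we describe the algorithms with exact real arithmetic. Solving the relaxation to inverse-polynomial accuracy only perturbs the parameter $\gamma$ and the cutoff for negative excess by inverse-polynomial amounts, which the strict inequalities and $o(1)$ terms below absorb.

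\section{Threshold rounding of alternating embeddings}

In this section we analyze the following procedure.

\medskip
\noindent\textbf{Algorithm 1} (threshold rounding with threshold $t$).
\begin{enumerate}
\item Sample $g$. Let $X_i=\ip{g,v_i}$ and $S=\{i:X_i\ge t\}$.
\item Initialize the \emph{residuals} as $\rho_i=w_i$ for $i\in S$ and $\rho_i=0$ otherwise.
\item Go through the edges $ij$ of $G[S]$ in a fixed order. Set $m_{ij}=m_{ji}=\min(\rho_i,\rho_j)$ and subtract this amount from $\rho_i$ and from $\rho_j$.
\item Output $I=\{i:\rho_i>0\}$.
\end{enumerate}

\begin{theorem}[Result for threshold rounding]\label{thm:round}
Let $G$ be a weighted graph on at most $n$ vertices with a $\gamma$-alternating embedding, where $0<\gamma<\frac12$. Let
\[
t=\frac{2\gamma\sqrt{2\ln 2n}}{1-4\gamma^2}+3 .
\]
Then Algorithm~1 outputs an independent set $I$ with $\E\,w(I)\ge\frac12\tail(t)\,w(V)$.
\end{theorem}

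Once an edge has been processed, one of its endpoints has residual $0$. So $I$ is independent. From now on $\rho_i$ denotes the final residual. Since $\rho_i\le w_i$, we have $w(I)\ge\sum_i\rho_i$.

We may assume $w(V)=1$. Put $m_{ij}=0$ for all pairs that are not edges of $G[S]$, and define the \emph{load} of $i$ by
\[
\ell_i=\sum_j m_{ij}=w_i\mathbf 1[X_i\ge t]-\rho_i .
\]
Let
\[
q=\tail(t),\qquad \theta=\frac1q\sum_i\E\rho_i,\qquad p_i=\E\ell_i .
\]
Then $\sum_ip_i=(1-\theta)q$, and it suffices to show that $\theta\ge\frac12$.

For $k\ge0$, define
\begin{align*}
Z_k(i)&=\{(-1)^\ell v_j:\text{ there is a walk of length $\ell\le k$ from $i$ to $j$}\},\\
h_k(i,g)&=\max_{z\in Z_k(i)}\big\langle g,\ z-\ip{v_i,z}v_i\big\rangle .
\end{align*}
The function $h_k(i,\cdot)$ is $1$-Lipschitz and depends only on the component of $g$ orthogonal to $v_i$. Also $h_0(i,g)=0$. By the definition of an alternating embedding,
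\begin{equation}\label{eq:corr}
\ip{v_i,z}\ge1-2k\gamma\qquad\text{for all } z\in Z_k(i).
\end{equation}

The proof of Theorem~\ref{thm:round} combines two lemmas. The first holds for each fixed $g$.

\begin{lemma}[Extending a walk by one edge]\label{lem:step}
Suppose that $(k+1)\gamma\le\frac12$, that $ij\in E$, and that $X_i,X_j\ge t$. Then
\[
h_{k+1}(i,-g)\ \ge\ h_k(j,g)+2t\big(1-(2k+1)\gamma\big).
\]
\end{lemma}

\begin{proof}
Let $z\in Z_k(j)$ attain the maximum in $h_k(j,g)$, so that
\[
\ip{g,z}=h_k(j,g)+\ip{v_j,z}X_j .
\]
Prepending the edge $ij$ to the corresponding walk shows that $-z\in Z_{k+1}(i)$. Hence
\begin{align*}
h_{k+1}(i,-g)&\ge\big\langle -g,\ -z-\ip{v_i,-z}v_i\big\rangle\\
&=\ip{g,z}+\ip{v_i,-z}X_i\\
&=h_k(j,g)+\ip{v_j,z}X_j+\ip{v_i,-z}X_i .
\end{align*}
By \eqref{eq:corr}, we have $\ip{v_j,z}\ge1-2k\gamma$ and $\ip{v_i,-z}\ge1-2(k+1)\gamma$. Both lower bounds are nonnegative, and $X_i,X_j\ge t$. The claim follows.
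\end{proof}

The second lemma says that weighting by the loads introduces little bias.

\begin{lemma}[Loads are nearly unbiased]\label{lem:bias}
For every $i\in V$, let $f_i$ be a $1$-Lipschitz function of $g$ that depends only on the component of $g$ orthogonal to $v_i$. Then
\[
\Big|\sum_i\E[\ell_if_i]-\sum_ip_i\,\E f_i\Big|\le q\sqrt\theta .
\]
\end{lemma}

\begin{proof}
Let $\bar f_i=f_i-\E f_i$. The expression inside the absolute value equals $\sum_i\E[\ell_i\bar f_i]$.

The variables $X_i$ and $\bar f_i$ are independent, so $\E\big[\mathbf 1[X_i\ge t]\,\bar f_i\big]=0$. Therefore $\E[\ell_i\bar f_i]=-\E[\rho_i\bar f_i]$. Next, use $0\le\rho_i\le w_i\mathbf 1[X_i\ge t]$, independence, and Fact~\ref{fact:gauss} to get
\[
\sum_i\E[\rho_i\bar f_i^{\,2}]\le\sum_iw_i\,q\,\E\bar f_i^{\,2}\le q .
\]
By Cauchy--Schwarz,
\[
\Big|\sum_i\E[\rho_i\bar f_i]\Big|
\le\Big(\sum_i\E\rho_i\Big)^{1/2}\Big(\sum_i\E[\rho_i\bar f_i^{\,2}]\Big)^{1/2}
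\le\sqrt{\theta q}\cdot\sqrt q .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
Suppose for contradiction that $\theta<\frac12$. Let $r=\lfloor1/(2\gamma)\rfloor\ge1$ and
\[
\Psi_k=\sum_ip_i\,\E h_k(i,g).
\]
We have $\Psi_0=0$. Since $|Z_r(i)|\le2n$, Fact~\ref{fact:gauss} gives
\begin{equation}\label{eq:upper}
\Psi_r\le(1-\theta)q\sqrt{2\ln2n}.
\end{equation}

Fix $0\le k<r$ and write $c_k=2t(1-(2k+1)\gamma)$. Lemma~\ref{lem:step} applies to every ordered pair $(i,j)$ with $m_{ij}>0$. Multiply its conclusion by $m_{ij}$ and sum over all ordered pairs. Since $m_{ij}=m_{ji}$, we obtain for every $g$
\[
\sum_i\ell_i\,h_{k+1}(i,-g)\ \ge\ \sum_j\ell_j\,h_k(j,g)+c_k\sum_i\ell_i .
\]
Take expectations. Apply Lemma~\ref{lem:bias} on the left with $f_i(g)=h_{k+1}(i,-g)$ and on the right with $f_j(g)=h_k(j,g)$. As $g$ and $-g$ have the same distribution, this yields
\[
\Psi_{k+1}\ \ge\ \Psi_k+c_k(1-\theta)q-2q\sqrt\theta .
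\]
We have $\sum_{k<r}c_k=2tr(1-r\gamma)$. Summing over $k<r$ therefore gives
\begin{equation}\label{eq:lower}
\Psi_r\ \ge\ 2tr(1-r\gamma)(1-\theta)q-2rq\sqrt\theta .
\end{equation}
Comparing \eqref{eq:upper} and \eqref{eq:lower}, we find
\[
t\le\frac{\sqrt{2\ln2n}}{2r(1-r\gamma)}+\frac{\sqrt\theta}{(1-\theta)(1-r\gamma)} .
\]
Since $\frac12-\gamma<r\gamma\le\frac12$, we have $r\gamma(1-r\gamma)\ge\frac14-\gamma^2$. So the first term is at most $2\gamma\sqrt{2\ln2n}/(1-4\gamma^2)$. Since $\theta<\frac12$ and $1-r\gamma\ge\frac12$, the second term is at most $2\sqrt2<3$. This contradicts the choice of $t$.
\end{proof}

\begin{remark}
The number of vertices enters only through the bound on $|Z_r(i)|$. One may therefore replace $n$ by the largest size of a ball of radius $\lfloor1/(2\gamma)\rfloor$ in $G$.
\end{remark}

\section{Finding independent sets and vertex covers}

We first apply Theorem~\ref{thm:round} to the vertices of small excess in a vector solution.

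\begin{lemma}[Rounding a solution with small excess]\label{lem:apply}
Let $G$ have at most $n$ vertices and $w(V)=1$. Suppose we are given a vector solution and a number $\tau$ with
\[
b:=\sum_iw_iy_i^+<\tau\le\frac15 .
\]
Then a randomized polynomial-time algorithm finds, with probability at least $1-e^{-n}$, an independent set of weight at least
\[
\frac14\Big(1-\frac b\tau\Big)\tail(t),\qquad\text{where}\quad t=\frac{4\tau\sqrt{2\ln2n}}{1-16\tau^2}+3 .
\]
\end{lemma}

\begin{proof}
Let $U=\{i:y_i\le\tau\}$. By Markov's inequality, $w(U)\ge1-b/\tau$. By \eqref{eq:excess}, every edge $ij$ of $G[U]$ has $d(v_i,-v_j)=d(-v_i,v_j)\le2\tau$. For a walk $i_0,\dots,i_\ell$ in $G[U]$, the triangle inequalities \eqref{eq:tri} then give
\[
d\big(v_{i_0},(-1)^\ell v_{i_\ell}\big)\le\sum_{s=0}^{\ell-1}d\big((-1)^sv_{i_s},(-1)^{s+1}v_{i_{s+1}}\big)\le2\tau\ell .
\]
So the vectors form a $2\tau$-alternating embedding of $G[U]$.

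Run Algorithm~1 on $G[U]$, and let $q=\tail(t)$. The output has weight at most $w(U)$, and by Theorem~\ref{thm:round} its expected weight is at least $q\,w(U)/2$. Hence it has weight at least $q\,w(U)/4$ with probability at least $q/4$. Return the heaviest output among $\lceil4n/q\rceil$ independent runs. Since $\tau\le\frac15$, we have $t=O(\sqrt{\ln 2n})$, so the number of runs is polynomial in $n$.
\end{proof}

\subsection{Independent sets and colorings}

For $0<\e\le\frac1{10}$, let
\[
\kappa(\e)=\frac{16\e^2}{(1-16\e^2)^2}.
\]

\begin{theorem}[Result for independent sets]\label{thm:is}
Fix $0<\e\le\frac1{10}$. Let $G$ have at most $n$ vertices and an independent set of weight at least $(\frac12-\e)w(V)$. Then a randomized polynomial-time algorithm finds, with probability at least $1-e^{-n}$, an independent set of weight at least $n^{-\kappa(\e)-o(1)}\,w(V)$.
\end{theorem}

\begin{proof}
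Assume that $w(V)=1$ and that $n$ is large. Compute an optimal vector solution. Since $G$ has a vertex cover of weight at most $\frac12+\e$, we have $\sum_iw_iy_i\le\e$.

Let $\eta=1/\ln n$ and $A=\{i:y_i<0\}$. If $w(A)\ge\eta$, return the independent set $A$. Otherwise, since $y_i\ge-\frac12$ for all $i$,
\[
b=\sum_iw_iy_i^+\le\e+\frac{w(A)}2\le\e+\frac\eta2 .
\]
Apply Lemma~\ref{lem:apply} with $\tau=\e+\eta\le\frac15$. Then $1-b/\tau\ge\eta/(2\tau)\ge\eta$ and $t^2/2=(\kappa(\e)+o(1))\ln n$. By Fact~\ref{fact:gauss}, the resulting set has weight at least $\frac\eta4\tail(t)\ge n^{-\kappa(\e)-o(1)}$.
\end{proof}

\begin{corollary}[Result for colorings]\label{cor:col}
Fix $0<\e\le\frac25$. A randomized polynomial-time algorithm colors every $n$-vertex graph of fractional chromatic number at most $2+\e$ with $n^{\kappa(\e/4)+o(1)}$ colors, with high probability.
\end{corollary}

\begin{proof}
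Every induced subgraph has an independent set of relative size at least $1/(2+\e)\ge\frac12-\frac\e4$. Use Theorem~\ref{thm:is} to repeatedly remove an independent set containing a fraction $\delta=n^{-\kappa(\e/4)-o(1)}$ of the remaining vertices. No vertex is left after $\delta^{-1}\ln n+1$ rounds.
\end{proof}

\subsection{Vertex covers}

\begin{theorem}[Result for vertex cover]\label{thm:vc}
Fix $0<c<1/\sqrt2$. For all large enough $n$, a randomized polynomial-time algorithm takes a weighted $n$-vertex graph $G$ and outputs, with probability at least $1-e^{-n}$, a vertex cover of weight at most
\[
\Big(2-c\sqrt{\frac{\ln\ln n}{\ln n}}\,\Big)\cdot\sdp(G).
\]
\end{theorem}

We use the preprocessing of Nemhauser and Trotter \cite{NT75}. They show that a minimum-weight fractional vertex cover $z^*$ with values in $\{0,\frac12,1\}$ exists and can be computed in polynomial time. Let $V_0$, $V_{1/2}$, and $V_1$ be its level sets, and let $G'=G[V_{1/2}]$. All neighbors of vertices in $V_0$ lie in $V_1$. Hence adding $V_1$ to a vertex cover of $G'$ gives a vertex cover of $G$.

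\begin{lemma}[Preprocessing respects the relaxation]\label{lem:nt}
We have $\sdp(G')\ge\frac12w(V_{1/2})$ and $\sdp(G)\ge w(V_1)+\sdp(G')$.
\end{lemma}

\begin{proof}
Every fractional cover of $G'$, extended by $z^*$ outside $V_{1/2}$, is a fractional cover of $G$. By the optimality of $z^*$, it has weight at least $\frac12w(V_{1/2})$ on $V_{1/2}$. With \eqref{eq:excess}, this proves the first claim.

For the second claim, take an optimal vector solution for $G$ and let $z_i=\frac12+y_i$. Define $z'=(z+z^*)/2$ on $V_0\cup V_1$ and $z'=\frac12$ on $V_{1/2}$. Edges inside $V_0\cup V_1$ are covered by convexity, and edges inside $V_{1/2}$ are covered as well. Every other edge joins $V_{1/2}$ to $V_1$, where $z'\ge\frac12$. So $z'$ is a fractional cover.

The optimality of $z^*$ now gives $\sum_{i\in V_0\cup V_1}w_iz_i\ge w(V_1)$. The vectors of $V_{1/2}$ form a vector solution for $G'$, so $\sum_{i\in V_{1/2}}w_iz_i\ge\sdp(G')$. Adding the two inequalities proves the claim.
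\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vc}]
By Lemma~\ref{lem:nt}, it suffices to achieve the stated ratio for $G'$, which has at most $n$ vertices. If $w(V_{1/2})=0$, take all of $V_{1/2}$. Otherwise normalize so that $w(V_{1/2})=1$, which gives $\sdp(G')\ge\frac12$.

Fix constants $c<c_1<c_2<1/\sqrt2$ and set
\[
\e=\frac{c_1}4\sqrt{\frac{\ln\ln n}{\ln n}},\qquad
\tau=\frac{c_2}4\sqrt{\frac{\ln\ln n}{\ln n}} .
\]
Compute an optimal vector solution for $G'$. Let $A=\{i:y_i<0\}$, $a=w(A)$, and $b=\sum_iw_iy_i^+$.

\paragraph{Case 1: $b\ge\e$.}
Output the complement of $A$, which is a vertex cover of weight $1-a$. Since $y_i\ge-\frac12$ on $A$, we have $\sdp(G')\ge\frac12+b-\frac a2$. The ratio is therefore at most
\[
\frac{2(1-a)}{1-a+2b}\le\frac2{1+2b}\le\frac2{1+2\e}.
\]

\paragraph{Case 2: $b<\e$.}
Apply Lemma~\ref{lem:apply} with the chosen $\tau$. Its threshold is $t=(c_2+o(1))\sqrt{2\ln\ln n}$. By Fact~\ref{fact:gauss}, we obtain an independent set of weight at least
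\[
\frac14\Big(1-\frac{c_1}{c_2}\Big)\tail(t)\ \ge\ (\ln n)^{-c_2^2-o(1)} .
\]
We have $c_2^2<\frac12$ and $\e=(\ln n)^{-1/2+o(1)}$, so this weight exceeds $2\e$ for large $n$. Output the complement. Since $\sdp(G')\ge\frac12$, the ratio is at most $2(1-2\e)\le2/(1+2\e)$.

In both cases the ratio is at most
\[
\frac2{1+2\e}=2-(c_1-o(1))\sqrt{\frac{\ln\ln n}{\ln n}},
\]
which is at most the claimed bound for large $n$.
\end{proof}

\section{Integrality gaps}

In this section we show that neither guarantee can be improved for this relaxation, apart from constants. The graphs and the vector solution are those of \cite{Cha02,HMM08}, up to the choice of parameters.

\begin{theorem}[Limits of the relaxation]\label{thm:gap}
The following statements hold for unit weights.
\begin{enumerate}
\item For infinitely many $n$, there is an $n$-vertex graph $G$ in which every vertex cover has size at least $\big(2-O(\sqrt{\log\log n/\log n})\big)\sdp(G)$.
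\item For every small enough $\e>0$ and infinitely many $n$, there is an $n$-vertex graph $G$ with $\sdp(G)\le(\frac12+\e)n$ and no independent set larger than $n^{1-\Omega(\e^2)}$.
\end{enumerate}
\end{theorem}

For even integers $m$ and $\gamma m$, let $G_{m,\gamma}$ be the graph on $\{\pm1\}^m$ that joins two points at Hamming distance exactly $(1-\gamma)m$. We use the theorem of Frankl and R\"odl \cite{FR87} in the quantitative form given in \cite{GMPT10}.

\begin{fact}[Frankl--R\"odl]\label{fact:fr}
There are absolute constants $K,\gamma_0>0$ such that, for $0<\gamma\le\gamma_0$, every independent set of $G_{m,\gamma}$ has size at most $m\,e^{-\gamma^2m/K}\,2^m$.
\end{fact}

\begin{lemma}[Vector solution]\label{lem:vec}
For $0<\gamma\le\frac18$, we have $\sdp(G_{m,\gamma})\le(\frac12+7\gamma)2^m$.
\end{lemma}

\begin{proof}
Let $\lambda=1-2\gamma$, so that adjacent points $u,u'$ have $\ip{u,u'}/m=-\lambda$. Let $k$ be the smallest even integer that is at least $1/(2\gamma)$, and put
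\[
a=\frac1{1+k\lambda^{k-1}},\qquad \varphi(z)=(1-a)z+az^k .
\]
Since $\lambda^{k-1}\ge(3/4)^5>\frac15$, we have $a\le5/k\le10\gamma$. The function $\varphi$ is convex and satisfies $\varphi'(-\lambda)=0$. Its minimum is therefore
\[
\varphi(-\lambda)=-(1-a)\lambda(1-1/k)\in(-1,0).
\]
Define $\beta\in(0,1)$ by $\frac{1-\beta}{1+\beta}=-\varphi(-\lambda)$. Then
\[
\beta\le1+\varphi(-\lambda)\le a+2\gamma+1/k\le14\gamma .
\]

For $u\in\{\pm1\}^m$, let
\[
\psi(u)=\sqrt{1-a}\,\frac u{\sqrt m}\ \oplus\ \sqrt a\,\Big(\frac u{\sqrt m}\Big)^{\otimes k},
\qquad
v_u=-\beta v_0+\sqrt{1-\beta^2}\,\psi(u),
\]
where $v_0$ is a unit vector orthogonal to all $\psi(u)$. Every vertex has excess $\beta/2\le7\gamma$. Moreover,
\[
\ip{v_u,v_{u'}}=\beta^2+(1-\beta^2)\,\varphi\big(\ip{u,u'}/m\big)\ \ge\ 2\beta-1,
\]
with equality on edges. This equality is exactly \eqref{eq:edge}.

The inequalities \eqref{eq:tri} say that
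\[
1+s_1s_2\ip{e_1,e_2}+s_1s_3\ip{e_1,e_3}+s_2s_3\ip{e_2,e_3}\ge0
\]
for all signs $s_1,s_2,s_3$ and all vectors $e_1,e_2,e_3$ of the solution. There are three cases.
\begin{itemize}
\item None of the vectors is $v_0$. The Gram matrix of the vectors $v_u$ is a convex combination of matrices $(f(u)f(u'))_{u,u'}$ with $f$ taking values in $\{\pm1\}$. Here $f$ is the constant $1$, a coordinate, or a product of $k$ coordinates. Each such matrix satisfies the inequality.
\item Exactly one vector, say $e_1$, is $v_0$. If $s_2=s_3$, the left side is at least $1-2\beta+\ip{e_2,e_3}\ge0$. Otherwise it equals $1-\ip{e_2,e_3}\ge0$.
\item At least two vectors, say $e_1$ and $e_2$, are $v_0$. The left side is $0$ or $2\pm2\ip{v_0,e_3}\ge0$.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Let $n=2^m$ with $m$ large and even.

For the first statement, let $\gamma m$ be the smallest even integer that is at least $\sqrt{2Km\ln m}$. By Fact~\ref{fact:fr}, every vertex cover has size at least $(1-1/m)n$. By Lemma~\ref{lem:vec}, the gap is at least
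\[
\frac{1-1/m}{\frac12+7\gamma}=2-O\Big(\sqrt{\frac{\ln m}{m}}\Big)=2-O\Big(\sqrt{\frac{\log\log n}{\log n}}\Big).
\]

For the second statement, fix a rational $\gamma\in[\e/8,\e/7]$ and take $m$ such that $\gamma m$ is even. Lemma~\ref{lem:vec} gives $\sdp(G_{m,\gamma})\le(\frac12+\e)n$. By Fact~\ref{fact:fr}, every independent set has size at most $m\,e^{-\e^2m/(64K)}\,n=n^{1-\Omega(\e^2)}$.
\end{proof}

\end{document}
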